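\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Random restrictions and the chromatic polynomial]{Random restrictions of matroids \\ and the chromatic polynomial of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

The proper $q$-colorings of a finite simple graph are counted by a polynomial in $q$, the \emph{chromatic polynomial}, whose study goes back to Birkhoff. Up to a power of $q$, it is the characteristic polynomial of the cycle matroid of the graph. For a matroid $M$ of rank $r$, with lattice of flats $\mathscr{L}$ and M\"obius function $\mu$, we write the \emph{characteristic polynomial} as
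\[
\chi_M(q)=\sum_{F \in \mathscr{L}} \mu(\hat 0,F)\, q^{r-\rk F}=w_0q^r-w_1q^{r-1}+\cdots+(-1)^r w_r.
\]

A sequence $(a_k)$ is \emph{log-concave} if any three consecutive terms satisfy $a_{k-2}a_k \le a_{k-1}^2$. For positive terms this forces unimodality. Read \cite{Read} and Hoggar \cite{Hoggar} conjectured, respectively, the unimodality and the log-concavity of $(w_k)$ for graphs, and Rota, Heron, and Welsh extended the conjectures to matroids \cite{Rota,Heron,Welsh}. Huh \cite[Theorem 3]{Huh} proved that, for $M$ representable in characteristic zero, the coefficients of $\chi_M$ alternate in sign, are log-concave, and have no internal zeros. Huh and Katz \cite{HK} removed the condition on the characteristic, and Adiprasito, Huh, and Katz \cite{AHK} removed representability. Our purpose is to prove the result, in this last generality, by elementary calculus.

\begin{theorem}\label{main}
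For every matroid, $w_0,w_1,\ldots,w_r$ is a log-concave sequence of positive integers.
\end{theorem}

Here is the plan. Let $M$ be a loopless matroid on $E$. The inequality $w_{k-2}w_k \le w_{k-1}^2$ says that the polynomial $\sum_{j \le k} w_j s^{k-j}/(k-j)!$ is log-concave at $s=0$. Keep each $i \in E$ independently with probability $1-e^{-y_i}$, and let $Z(s,y)$ be the expectation of this polynomial for the resulting restriction of $M$. We show that $Z$ is log-concave jointly in $s>0$ and $y \ge 0$, by induction on $k$ and three observations.
\begin{enumerate}
\item Differentiating $Z$ in $y_i$ contracts $i$, lowers $k$ by one, and multiplies by $e^{-y_i}$ (Lemma \ref{contraction}).
\item $Z$ is log-concave at $y=0$, where its Hessian involves only the subsets of $E$ with at most two elements (Lemma \ref{origin}).
\item If $f$ is log-concave at a point and $\partial_i f$ is log-concave, then $f$ stays log-concave as the $i$-th coordinate increases (Lemma \ref{propagation}).
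\end{enumerate}
Theorem \ref{main} is the limit $y \to \infty$, $s \to 0$. Besides the definitions of matroid theory, the proof uses Taylor's formula and the solvability of linear ordinary differential equations.

The Hodge-theoretic proof of \cite{AHK} was shortened in \cite{BES,BHMPW}. The simplest earlier proof known to us is that of Br\"and\'en and Leake \cite{BL}, which is expounded in \cite{Katz} and recast in \cite{LLO}. They build a volume polynomial for each interval of $\mathscr{L}$, with a variable for each flat inside it, and show that it is invariant under translation by modular functions. They prove it Lorentzian on the cone of strictly submodular functions, using the Perron--Frobenius theorem and the product theorem of \cite{BH}. Finally they use Weisner's theorem to find the coefficients of $\chi_M(q)/(q-1)$ among its mixed derivatives. For graphs, Zhang and Dong \cite{ZD} recently gave a direct inductive bound on the signature of a quadratic form indexed by the flats of two consecutive ranks. The proof below needs no volume polynomial, no cone of submodular functions, no eigenvalue or connectivity argument, and no theory of Lorentzian polynomials. It works with one explicit sum over subsets, from which the $w_k$ are read off directly. It does not recover the Hodge--Riemann relations, the strict inequalities of \cite{ZD}, or the ultra-log-concavity obtained in \cite{DLM}.

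Several of the ideas are borrowed. The function $Z$ is a variant of the multivariate Tutte polynomial \cite{Sokal}. Realizing contraction as differentiation, and ending with a quadratic form governed by parallel classes, is the method by which Anari, Liu, Oveis Gharan, and Vinzant \cite{ALOV} and Br\"and\'en and Huh \cite{BH} proved Mason's conjecture on independent sets. Deriving inequalities for coefficients from log-concave functions and their derivatives goes back at least to Gurvits \cite{Gurvits}. The arguments of \cite{ALOV,BH} concern homogeneous polynomials with nonnegative coefficients, which $Z$ is not, and Lemma \ref{propagation} replaces their inductive step. That lemma can be seen as a local form of Pr\'ekopa's theorem on integrals of log-concave functions \cite{Prekopa}, or as a continuous relative of Oppenheim's trickle-down theorem \cite{Oppenheim}; a different continuous version appears in \cite{AKV}. Its proof is the usual comparison argument for a matrix Riccati inequality. What we believe to be new is the log-concavity of $Z$, and its proof by propagation from $y=0$.

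\section{Preliminaries}

\subsection{Whitney's expansion}

Let $M$ be a matroid on a finite set $E$, with rank function $\rk$; our terminology is that of \cite{Welsh}. If $i \in E$ is not a loop, the deletion $M\setminus i$ and the contraction $M/i$ are the matroids on $E \setminus i$ with
\begin{equation}\label{minors}
\rk_{M \setminus i} S=\rk S, \qquad \rk_{M/i} S=\rk(S \cup i)-1.
\end{equation}
If $M$ has no loops, then $E$ is partitioned into \emph{parallel classes}: a two-element set has rank one if it lies in a class, and rank two otherwise.

Deleting loops, or all but one element of a parallel class, changes neither $\mathscr{L}$ nor $\chi_M$ as defined above. The next lemma is classical \cite{Whitney,Rota64}, and we include its proof.

\begin{lemma}[Whitney, Rota]\label{whitney}
If $M$ is loopless of rank $r$, then
\[
w_j=\sum_{S \subseteq E,\ \rk S=j} (-1)^{|S|-j}>0 \qquad \text{for $0 \le j \le r$}.
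\]
\end{lemma}

\begin{proof}
Let $\nu(F)$ be the sum of $(-1)^{|S|}$ over the sets $S$ with closure $F$. For a flat $G$, the sum $\sum_{F \le G} \nu(F)=\sum_{S \subseteq G} (-1)^{|S|}$ is $1$ if $G=\varnothing$ and $0$ otherwise. Hence $\nu(F)=\mu(\hat 0,F)$, which gives the formula.

For positivity, we induct on $|E|$ and may assume that $M$ is simple. We have $w_0=1$. For $1 \le j \le r$, choose $i \in E$. Both $M \setminus i$ and $M/i$ are loopless, and the formula with \eqref{minors} gives $w_j(M)=w_j(M \setminus i)+w_{j-1}(M/i)$, where a coefficient with index above the rank is zero. By induction the first term is nonnegative and the second is positive.
\end{proof}

\subsection{Log-concave functions}

We say that a smooth function $f$ is \emph{log-concave at} a point $x$ if $f(x)>0$ and the Hessian
\begin{equation}\label{hessian}
\nabla^2 \log f=\frac{\nabla^2 f}{f}-\frac{(\nabla f)(\nabla f)^{T}}{f^2}
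\end{equation}
is negative semidefinite at $x$. It is log-concave on a set if it is so at each point of the set. Note that positivity is part of the definition. The property is preserved by composition with an affine map, and by multiplication by the exponential of a linear form. In one variable it reads $f>0$ and $ff'' \le (f')^2$.

\section{The main results}

\subsection{Random restrictions of matroids}

In what follows, $g$ is a smooth function on $(0,\infty)$ and $g^{(j)}$ is its $j$-th derivative. Only $g(s)=s^k/k!$ is needed for Theorem \ref{main}.

\begin{definition}\label{Z}
For a matroid $M$ on $E$, possibly with loops, define a smooth function on $(0,\infty) \times \mathbb{R}^E$ by
\[
Z_{M,g}(s,y)=\sum_{S \subseteq E} (-1)^{|S|-\rk S}\, g^{(\rk S)}(s) \prod_{i \in S} \big(1-e^{-y_i}\big).
\]
We call $g$ \emph{admissible} if $Z_{M,g}$ is log-concave on $(0,\infty) \times [0,\infty)^E$ for every matroid $M$.
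\end{definition}

\noindent The product over $S$ is the probability that all of $S$ is kept in the random restriction of the introduction. We will use only the formula.

\begin{example}\label{one}
For $g=1$, only the sets consisting of loops contribute. If $L$ is the set of loops of $M$, then
\[
Z_{M,1}=\sum_{S \subseteq L}\, \prod_{i \in S} \big(e^{-y_i}-1\big)=\prod_{i \in L} e^{-y_i}.
\]
Thus the constant function $1$ is admissible.
\end{example}

\begin{theorem}\label{A}
Suppose that $g$ is log-concave and $g'+g'' \ge 0$ on $(0,\infty)$. If $g'$ is admissible, then so is $g$.
\end{theorem}

\noindent The proof is in Section \ref{proof}.

\begin{example}
The choice of coordinates matters. If $M$ consists of two parallel elements and $g(s)=s$, then $Z_{M,g}=s+1-e^{-y_1-y_2}$, which is concave. In the coordinates $p_i=1-e^{-y_i}$ the same function is $s+p_1+p_2-p_1p_2$. On the line $p=(\frac12+t,\frac12-t)$ it equals $s+\frac34+t^2$, which is not log-concave at $t=0$.
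\end{example}

\subsection{Log-concavity of characteristic polynomials}

Let $M$ be loopless and let $g$ be admissible. For each fixed $y \ge 0$, the function $s \mapsto Z_{M,g}(s,y)$ is log-concave. It is a linear combination of $g,g',\ldots,g^{(r)}$, and by Lemma \ref{whitney} the coefficient of $g^{(j)}$ tends to $w_j$ when all the $y_i$ tend to infinity. Therefore
\begin{equation}\label{limit}
P=\sum_{j=0}^r w_j\, g^{(j)} \qquad \text{satisfies} \qquad P \ge 0 \quad \text{and} \quad PP'' \le (P')^2 \quad \text{on $(0,\infty)$}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $M$ is loopless. The $w_j$ are positive integers by Lemma \ref{whitney}. Put $g_k(s)=s^k/k!$. For $k \ge 1$, the function $g_k$ is log-concave, $g_k'+g_k'' \ge 0$, and $g_k'=g_{k-1}$. By Example \ref{one} and Theorem \ref{A}, every $g_k$ is admissible. For $2 \le k \le r$, taking $g=g_k$ in \eqref{limit} gives
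\[
P(s)=w_k+w_{k-1}s+w_{k-2}\frac{s^2}{2}+\cdots+w_0\frac{s^k}{k!}.
\]
Letting $s \to 0$ in $PP'' \le (P')^2$, we obtain $w_kw_{k-2} \le w_{k-1}^2$.
\end{proof}

The proofs in \cite{Huh,HK,AHK,BL} pass through the corresponding statement for $\chi_M(q)/(q-1)$. We did not need it, but it follows from another choice of $g$.

\begin{corollary}\label{reduced}
Let $M$ have rank $r \ge 1$, and write $\chi_M(q)/(q-1)=\sum_{j=0}^{r-1} (-1)^j b_j q^{r-1-j}$. Then $b_0,\ldots,b_{r-1}$ is a log-concave sequence of positive integers.
\end{corollary}

\begin{proof}
The function $h_{-1}(s)=e^{-s}$ is admissible, because $Z_{N,h_{-1}}=e^{-s}\prod_i e^{-y_i}$ for every matroid $N$. For $k \ge 0$, put
\[
h_k(s)=\int_0^s e^{-t} g_k(s-t)\,dt=e^{-s}\int_0^s \varphi(t)\,dt, \qquad \text{where } \varphi(t)=e^t g_k(t).
\]
The first expression gives $h_k'=h_{k-1}$. The second gives $h_k+h_k'=g_k$, so $h_k'+h_k'' \ge 0$. Since $\varphi'/\varphi=1+k/t$ is nonincreasing,
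\[
\frac{\varphi'(s)}{\varphi(s)} \int_0^s \varphi(t)\,dt \le \int_0^s \varphi'(t)\,dt \le \varphi(s).
\]
Thus $\int_0^s \varphi$ is log-concave, and so is $h_k$. By Theorem \ref{A}, every $h_k$ is admissible.

We may assume that $M$ is loopless. Setting $b_{-1}=b_r=0$, we have $w_j=b_j+b_{j-1}$, so the $b_j$ are integers. For $0 \le k<r$, taking $g=h_k$ in \eqref{limit} gives
\[
P=\sum_{j=0}^{r-1} b_j\,(h_k+h_k')^{(j)}=b_k+b_{k-1}s+\cdots+b_0\frac{s^k}{k!}.
\]
Letting $s \to 0$ shows that the sequence $(b_k)$ is nonnegative and log-concave. Its end terms $b_0=w_0$ and $b_{r-1}=w_r$ are positive. If another term $b_j$ were zero, we would have $b_{j-1}b_{j+1}=w_jw_{j+1}>0=b_j^2$, a contradiction.
\end{proof}

\section{Random restrictions of matroids}\label{proof}

\subsection{Proof of Theorem \ref{A}}

We take the three observations of the introduction in turn.

\begin{lemma}\label{contraction}
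If $i$ is a loop of $M$, then $Z_{M,g}=e^{-y_i}Z_{M \setminus i,g}$. If $i$ is not a loop, then
\[
\frac{\partial Z_{M,g}}{\partial y_i}=e^{-y_i}\,Z_{M/i,g'}.
\]
\end{lemma}

\begin{proof}
In Definition \ref{Z}, the sets not containing $i$ contribute $Z_{M \setminus i,g}$, which does not depend on $y_i$. The sets containing $i$ contribute $-(1-e^{-y_i})Z_{M \setminus i,g}$ if $i$ is a loop, and by \eqref{minors} they contribute $(1-e^{-y_i})Z_{M/i,g'}$ if it is not.
\end{proof}

\begin{lemma}\label{origin}
Suppose that $g$ is log-concave and $g'+g'' \ge 0$ on $(0,\infty)$. If $M$ is loopless, then $Z_{M,g}$ is log-concave at $(s,0)$ for every $s>0$.
\end{lemma}

\begin{proof}
With $C$ running over the parallel classes of $M$, put
\[
Y=\sum_{i \in E} y_i, \qquad Q=\sum_C \Big(\sum_{i \in C} y_i\Big)^2.
\]
We expand $Z_{M,g}$ to second order in $y$, so that only the sets with $|S| \le 2$ matter. The empty set contributes $g(s)$. A singleton contributes $g'(s)(y_i-y_i^2/2)$, a parallel pair contributes $-g'(s)y_iy_j$, and any other pair contributes $g''(s)y_iy_j$. Hence
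\begin{align*}
Z_{M,g}(s,y)&=g(s)+g'(s)\Big(Y-\frac{Q}{2}\Big)+g''(s)\,\frac{Y^2-Q}{2}+O\big(|y|^3\big)\\
&=g(s+Y)-\frac{g'(s)+g''(s)}{2}\,Q+O\big(|y|^3\big).
\end{align*}
The remainder is smooth and is $O(|y|^3)$ for every $s$, so all its derivatives of order at most two in $(s,y)$ vanish at $y=0$. Also $Q$ is a sum of squares of linear forms in $y$. Thus, at $(s,0)$, the functions $Z_{M,g}$ and $g(s+Y)$ have the same value and the same gradient, and the Hessian of the first is that of the second minus a positive semidefinite matrix. Since $g(s+Y)$ is log-concave at $(s,0)$, formula \eqref{hessian} shows that $Z_{M,g}$ is too.
\end{proof}

The last lemma does not involve matroids. Write $\mathbf{e}_i$ for the $i$-th standard basis vector of $\mathbb{R}^n$, and $\partial_i$ for the derivative in that direction.

\begin{lemma}\label{propagation}
Let $f$ be smooth near the segment $\{x+t\mathbf{e}_i \mid 0 \le t \le a\}$ in $\mathbb{R}^n$. If $f$ is log-concave at $x$ and $\partial_i f$ is log-concave at every point of the segment, then $f$ is log-concave at $x+a\mathbf{e}_i$.
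\end{lemma}

\begin{proof}
Since $f(x)>0$ and $\partial_i f>0$, the function $f$ is positive on the segment. Near the segment, put
\[
H=\nabla^2 \log f, \qquad \rho=\partial_i \log f>0.
\]
Then $\nabla \rho=H\mathbf{e}_i$ and $\nabla^2 \rho=\partial_i H$. As $\partial_i f=f\rho$, formula \eqref{hessian} applied to $\rho$ gives
\begin{equation}\label{riccati}
\nabla^2 \log \partial_i f=H+\frac{\partial_i H}{\rho}-\frac{(H\mathbf{e}_i)(H\mathbf{e}_i)^T}{\rho^2}.
\end{equation}
Now regard $f$, $H$, and $\rho$ as functions of $t$ along the segment. Given $u \in \mathbb{R}^n$, let $v:[0,a] \to \mathbb{R}^n$ solve the linear differential equation
\[
\frac{dv}{dt}=-\frac{\mathbf{e}_i^THv}{2\rho}\,\mathbf{e}_i, \qquad v(a)=u.
\]
Its coefficients are continuous, so the solution exists on all of $[0,a]$. By the product rule and \eqref{riccati},
\begin{align*}
\frac{d}{dt}\big(f\,v^THv\big)&=f\rho\; v^THv+f\,v^T(\partial_i H)v-\frac{f}{\rho}\,\big(\mathbf{e}_i^THv\big)^2\\
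&=f\rho\; v^T\big(\nabla^2 \log \partial_i f\big)v\ \le\ 0.
\end{align*}
The quantity $f\,v^THv$ is nonpositive at $t=0$, and hence also at $t=a$. Therefore $u^THu \le 0$ at $x+a\mathbf{e}_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $M$ be a matroid on $E$, and let $s>0$ and $y \in [0,\infty)^E$. We must show that $Z_{M,g}$ is log-concave at $(s,y)$. By the first part of Lemma \ref{contraction}, we may assume that $M$ is loopless. By the second part and the admissibility of $g'$, each $\partial Z_{M,g}/\partial y_i$ is log-concave on $(0,\infty) \times [0,\infty)^E$. By Lemma \ref{origin}, $Z_{M,g}$ is log-concave at $(s,0)$. Move from $(s,0)$ to $(s,y)$ by increasing one coordinate at a time. By Lemma \ref{propagation}, each move preserves the log-concavity of $Z_{M,g}$.
\end{proof}

\end{document}
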